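\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\title{Harmonic manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\ol{\overline}
\newcommand\calA{\mathcal{A}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
A Riemannian manifold is harmonic if its volume density in polar coordinates depends only on the radius. We prove that a complete harmonic manifold with sectional curvature bounded above by a negative constant is locally symmetric, without assuming a compact quotient or a transitive isometry group. We also prove that the Cayley hyperbolic plane is determined among harmonic manifolds by its volume density.
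\end{abstract}
\maketitle

\section{Introduction}
A basic question on harmonic manifolds is to decide when they are symmetric. The {\it Lichnerowicz conjecture} asserted that every harmonic manifold is flat or locally symmetric of rank one. It was proved by Szab\'o \cite{Sz} for compact simply connected manifolds, and it holds in dimensions at most five, the last case being due to Nikolayevsky \cite{Ni}. In general it is false: Damek--Ricci \cite{DR} found nonsymmetric homogeneous examples, the smallest of dimension seven. Heber \cite{He} showed that there are no other simply connected homogeneous counterexamples.

The nonsymmetric Damek--Ricci spaces have nonpositive curvature, but they always contain planes of zero curvature \cite{Do}. This leaves the conjecture open in negative curvature. For closed negatively curved manifolds it follows from the works of Benoist--Foulon--Labourie \cite{BFL}, Foulon--Labourie \cite{FL} and Besson--Courtois--Gallot \cite{BCG}; see \cite{Kn} and the recent preprint \cite{Cl} for closed manifolds without this curvature assumption. All of these results require a compact quotient.

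A related question is whether a hyperbolic space is determined among harmonic manifolds by its volume density. Ramachandran--Ranjan \cite{RR} proved this for $\R H^n$, and for $\C H^N$ and $\mathbb{H}H^N$ among K\"ahler and quaternionic K\"ahler manifolds, respectively. For $\mathbb{H}H^N$ with $N\ge3$ an extra assumption is necessary, because there are nonsymmetric Damek--Ricci spaces with the same density.

We prove the conjecture under a negative upper curvature bound, and we answer the second question in all remaining cases, including the Cayley plane $\mathbb{O}H^2$:

\begin{thm}\label{main-thm}
Let $M$ be a complete, simply connected, noncompact, nonflat harmonic manifold. Then $M$ is a symmetric space of rank one if any one of the following conditions holds:
\begin{enumerate}[\rm (i)]
\item the sectional curvature of $M$ is bounded above by a negative constant;
\item $M$ has the volume density of $\R H^n$, $\C H^N$, $\mathbb{H}H^2$ or $\mathbb{O}H^2$;
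\item $M$ is K\"ahler;
\item there is no nonsymmetric Damek--Ricci space of the same dimension as $M$.
\end{enumerate}
\end{thm}

Condition (iv) covers the dimensions $6, 8, 9, 10$; dimension six is listed as open in \cite{Le}. We prove the theorem by showing that every such $M$, with or without (i)--(iv), has a homogeneous limit along a generic ray (Proposition \ref{limit}). Each of the four conditions makes this limit symmetric. An algebraic rigidity property of its curvature tensor (Proposition \ref{rigid}) then forces $M$ to coincide with the limit. We do not prove the corresponding rigidity for nonsymmetric limits, so we do not decide whether all harmonic manifolds are locally homogeneous.

Several ingredients are adapted from earlier work. The continuation of Jacobi tensors into the Siegel upper half space, and the lower curvature bound that it implies, come from Lempert--Sz\H{o}ke \cite{LS}. Our proof of algebraicity follows the polarization method for holomorphic isometries of Calabi \cite{Ca} and Mok \cite{Mo}. The symmetry of the density about a conjugate point is classical for real conjugate points; see \cite{Be, Sz}. The two cubic curvature identities in \S\ref{identities} have been used together before, for example in \cite{AS, Le}.

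\section{Preliminaries}
\subsection{Harmonic manifolds and Jacobi tensors}\label{jacobi}
Throughout the paper, $(M, g)$ is a complete, simply connected, noncompact, nonflat harmonic manifold of dimension $n=m+1$. It is Einstein, real analytic, and has no conjugate points; see \cite[Chapter 6]{Be} and \cite{AS, Kn}. For a unit vector $v$, we write $R_v=R(\,\cdot\,, v)v$ for the {\it Jacobi operator} on $v^\perp$.

Let $\gamma$ be a unit speed geodesic, and trivialize its normal bundle by a parallel orthonormal frame. A {\it Jacobi tensor} is a matrix solution of $Y''+R_{\gamma'}Y=0$. Harmonicity means that there is a function $\theta$, the {\it volume density}, such that on every geodesic the Jacobi tensor with $Y(s)=0$, $Y'(s)=I$ satisfies $\det Y(t)=\theta(t-s)$. We have $\theta(-t)=(-1)^m\theta(t)$, and $\theta(t)>0$ for $t>0$.

Let $C, S$ be the Jacobi tensors with $C(0)=S'(0)=I$ and $C'(0)=S(0)=0$. For $t\ne0$ we set
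\[
Z(t):=-S(t)^{-1}C(t).
\]
The Wronskian relations $CS^T=SC^T$ and $S'C^T-C'S^T=I$ show that $Z$ is symmetric and
\begin{equation}\label{Z-prime}
Z'=(S^TS)^{-1}.
\end{equation}
They also show that the Jacobi tensor with $Y(s)=0$, $Y'(s)=I$ is
\begin{equation}\label{two-point}
Y(t)=S(t)C(s)^T-C(t)S(s)^T=S(t)\bigl(Z(t)-Z(s)\bigr)S(s)^T.
\end{equation}
Taking determinants, we obtain
\begin{equation}\label{det}
\det\bigl(Z(t)-Z(s)\bigr)=\frac{\theta(t-s)}{\theta(t)\theta(s)}.
\end{equation}
Near $t=0$, with $v=\gamma'(0)$, we have the Laurent expansion
\begin{equation}\label{Laurent}
Z(t)=-\frac1t I+\frac t3R_v+O(t^2).
\end{equation}

By \eqref{two-point}, $\theta(t-s)$ is a finite sum of products of a function of $t$ and a function of $s$. Hence the derivatives of $\theta$ span a finite dimensional space, and $\theta$ is an exponential polynomial; this is a theorem of Nikolayevsky \cite{Ni}. We regard $\theta$ as an entire function. If $E=(\theta, \theta', \dots, \theta^{(r)})$ is a basis of this space, then
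\[
\theta(t-s)=\beta\bigl(E(t), E(s)\bigr)
\]
for a real bilinear form $\beta$.

\subsection{Curvature identities}\label{identities}
For a symmetric form $h$ we set $(h\wedge h)_{ijkl}:=h_{ik}h_{jl}-h_{il}h_{jk}$. Our sign convention is such that the unit sphere has curvature tensor $g\wedge g$. We use orthonormal frames and sum over repeated indices. On algebraic curvature tensors we consider the cubic forms
\[
A(R):=R_{ijkl}R_{klpq}R_{pqij}, \quad B(R):=R_{ijkl}R_{ipkq}R_{jplq}, \quad Q:=17A-28B,
\]
and we denote the associated symmetric trilinear forms by the same letters.

On a harmonic manifold, the Einstein constant $\lambda=\tr R_v$ and the quantities $\tr R_v^2$ and $|R|^2$ are constants determined by $\theta$. Lichnerowicz's formula and the average of the third Ledger condition read
\begin{gather}
|\nabla R|^2=A(R)+4B(R)-2\lambda|R|^2, \label{Lich} \\
32\Bigl(n\lambda^3+\frac92\lambda|R|^2+\frac72A(R)-B(R)\Bigr)-27|\nabla R|^2=n(n+2)(n+4)L, \label{Ledger}
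\end{gather}
where $L$ is also a constant determined by $\theta$; see \cite[\S2.2]{AS}. If we substitute \eqref{Lich} into \eqref{Ledger}, the terms in $A$ and $B$ add up to $85A-140B=5Q$. Thus $Q(R)$ is a constant determined by $\theta$.

\subsection{Damek--Ricci spaces}\label{DRspaces}
Let $\mathfrak{z}$ be a Euclidean space of dimension $k\ge1$, and let $\mathfrak{v}\neq 0$ be an orthogonal Clifford module over it, with Clifford multiplications $J_Y$, $Y\in\mathfrak{z}$. The associated {\it Damek--Ricci space} is a solvable Lie group with Lie algebra $\R e_0\oplus\mathfrak{v}\oplus\mathfrak{z}$, equipped with a left invariant metric for which $e_0$ is a unit vector and the sum is orthogonal; see \cite[Chapter 4]{BTV}. After scaling, its density is $\sinh^mt\cosh^kt$, and left invariant fields satisfy
\begin{equation}\label{DR-conn}
\nabla_Ye_0=2Y, \quad \nabla_YU=-J_YU, \quad \nabla_YY'=-2\langle Y, Y'\rangle e_0
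\qquad (U\in\mathfrak{v},\ Y, Y'\in\mathfrak{z}).
\end{equation}
The Damek--Ricci spaces with $k=1$ are the spaces $\C H^N$, and those with $(m, k)=(7, 3)$ and $(15, 7)$ are $\mathbb{H}H^2$ and $\mathbb{O}H^2$.

We will use the following results.
\begin{enumerate}[(a)]
\item A Riemannian manifold is locally homogeneous if all its {\it scalar curvature invariants}, that is, the complete contractions of tensor products of the $\nabla^jR$, are constant \cite{PTV}. If it is also complete and simply connected, it is homogeneous \cite{Si}.
\item A simply connected homogeneous harmonic manifold is flat, symmetric of rank one, or homothetic to a nonsymmetric Damek--Ricci space \cite[Corollary 1.2]{He}.
\item A Damek--Ricci space with negative sectional curvature is symmetric \cite{Do}.
\end{enumerate}

\subsection{The Siegel upper half space}
Let $\mathfrak{H}$ be the set of complex symmetric $m\times m$ matrices with positive definite imaginary part. For $Z_1, Z_2\in\mathfrak{H}$ we have
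\begin{equation}\label{Siegel}
|\det(Z_1-\ol Z_2)|^2\ge|\det(Z_1-\ol Z_1)|\,|\det(Z_2-\ol Z_2)|,
\end{equation}
with equality only if $Z_1=Z_2$. Indeed, the ratio of the two sides is invariant under $Sp(2m, \R)$, so we may take $Z_1=iI$ and $Z_2=i\,{\rm diag}(d_j)$. Then \eqref{Siegel} reads $\prod(1+d_j)^2\ge\prod4d_j$.

\section{Proof of Theorem \ref{main-thm}}
\subsection{Continuation to a strip}
We set
\[
b:=\inf\{y>0\ |\ \theta(iy)=0\}\in(0, \infty].
\]

\begin{prop}\label{strip}
On every geodesic, the entries of $Z$ are algebraic over the field $\C(E)$, and $Z$ continues to a holomorphic map $\{0<\im t<b/2\}\to\mathfrak{H}$.
\end{prop}
\begin{proof}
Let $\mathcal{Y}$ be the complex Zariski closure of the analytic curve $\{(E(t), Z(t))\ |\ t>0\}$. It is irreducible and invariant under complex conjugation. Write $e^0$ for the first component of a vector $e$. By \eqref{det},
\begin{equation}\label{polarized}
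e_1^0\,e_2^0\det(Z_1-Z_2)=\beta(e_1, e_2) \quad\text{for all }(e_1, Z_1), (e_2, Z_2)\in\mathcal{Y}.
\end{equation}
Suppose that $(e, Z_1), (e, Z_2)\in\mathcal{Y}$ with $e^0\ne0$ and $Z_1, Z_2\in\mathfrak{H}$. By \eqref{polarized}, the three determinants in \eqref{Siegel} are all equal to $\beta(e, \ol e)/|e^0|^2$. Hence $Z_1=Z_2$. In other words, a fiber of $(e, Z)\mapsto e$ over $\{e^0\ne0\}$ contains at most one point with $Z\in\mathfrak{H}$.

Since $Z'(1)>0$, we have $Z(t_0)\in\mathfrak{H}$ for $t_0=1+i\varepsilon$ with small $\varepsilon>0$. Thus $(E(t_0), Z(t_0))$ is isolated in its fiber. By the theorem on dimensions of fibers, the projection of $\mathcal{Y}$ is generically finite onto its image. This proves the algebraicity.

Consequently $Z$ can be continued along every path in $\C\setminus\Sigma$, where $\Sigma$ is the zero set of a nonzero entire function. We include the zeros of $\theta$ in $\Sigma$. Every continuation stays in $\mathcal{Y}$, so \eqref{polarized} gives
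\[
\det\bigl(2i\im Z(t)\bigr)=\theta(2i\im t)/|\theta(t)|^2.
\]
This does not vanish for $0<\im t<b/2$. Hence $Z$ remains in $\mathfrak{H}$ along every path in this strip which starts at $t_0$ and avoids $\Sigma$. By the uniqueness above, the continuation is single valued. For real $\xi\ne0$, the function $\xi^TZ\xi$ has positive imaginary part, so its isolated singularities are removable and the positivity persists at them. Polarization completes the proof.
\end{proof}

\begin{lem}\label{lower}
We have $b<\infty$, and $R_v\ge-(\pi/b)^2$ for every unit vector $v$.
\end{lem}
\begin{proof}
Take a finite $b'\in(0, b]$ and put $\kappa=\pi/b'$. The function $w=\tanh\kappa t$ maps $\{0<\im t<b'/2\}$ conformally onto the upper half plane. For a real unit vector $\xi$, the function $\xi^TZ\xi$ of $w$ has positive imaginary part there. Near $w=0$ it is meromorphic and real, with polar part $-\kappa/w$. In its Herglotz representation this pole corresponds to the point mass at $0$. If we remove that mass, the remaining function has nonnegative derivative at $0$. By \eqref{Laurent},
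\[
Z(t)+(\kappa\coth\kappa t)I=\frac t3(R_v+\kappa^2)+O(t^2),
\]
and hence $R_v\ge-\kappa^2$.

If $b=\infty$, this gives $R_v\ge0$. Since $\lambda\le0$ by Myers' theorem, $M$ would then be flat.
\end{proof}

From now on we scale the metric so that $b=\pi/2$. Then
\begin{equation}\label{minus-four}
R_v\ge-4.
\end{equation}

We also need the algebraicity in families. Fix $o\in M$ and a coordinate ball $\mathcal{U}$ in the unit sphere of $T_oM$, with an analytic orthonormal tangent frame. Let $Z(v, t)$ be the tensor $Z$ of the geodesic $\exp_o(tv)$. It is analytic on $\mathcal{U}\times(0, \infty)$, and by \eqref{Z-prime} the metric in polar coordinates is
\begin{equation}\label{polar}
g=dt^2+g_t, \quad g_t^{-1}=\partial_tZ.
\end{equation}
Let $\calA$ be the ring of complex valued real analytic functions on $\mathcal{U}$.

\begin{lem}\label{family}
The entries of $Z(v, t)$ are algebraic over the fraction field of $\calA[E]$.
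\end{lem}
\begin{proof}
Choose a transcendence basis of $\C(E)$ among the components of $E$, and let $z$ be an entry of $Z$. Let $W_d(v, t)$ be the Wronskian, with respect to $t$, of all monomials of degree at most $d$ in $z$ and this basis. By Proposition \ref{strip}, for each $v$ there is a $d$ with $W_d(v, \cdot)\equiv0$. By Baire's theorem and analyticity, some $W_d$ vanishes identically.

For this $d$ the monomials are linearly dependent for every $v$. Thus all maximal minors of the matrix of their Taylor coefficients at $t=1$ vanish. The entries of this matrix lie in the integral domain $\calA$, so the monomials satisfy a nontrivial linear relation over $\calA$. This relation involves $z$, because the basis is algebraically independent.
\end{proof}

\subsection{Periodicity of the density}
\begin{prop}\label{periodic}
The density $\theta$ is a Laurent polynomial in $e^t$.
\end{prop}
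\begin{proof}
Let $k\ge1$ be the order of the zero of $\theta$ at $ib$. We will prove that
\begin{equation}\label{reflection}
\theta(ib-r)=(-1)^k\theta(ib+r).
\end{equation}
Together with the parity of $\theta$, this gives $\theta(t+2ib)=(-1)^{k+m}\theta(t)$. Then the exponential polynomial $\theta$ has period $4ib=2\pi i$, and the proposition follows.
\bigskip

\underline{Step 1}.\ We continue the metric. By Lemma \ref{family}, each entry of $Z$ has a minimal polynomial with coefficients in $\calA[E]$. Let $\delta(v, t)$ be the product of their leading coefficients and discriminants. Choose $v_0\in\mathcal{U}$ with $\delta(v_0, \cdot)\not\equiv0$. Then choose $t_1>0$ such that $\delta(v_0, \cdot)\,\theta$ has no zero on the segment joining $t_\pm:=t_1\pm ib/2$.

By the implicit function theorem, $Z(v, t)$ extends holomorphically to the product of a complex neighborhood of $v_0$ and a thin rectangle $D$ containing this segment. There $\det\partial_tZ=\theta^{-2}\ne0$. Hence \eqref{polar} defines a holomorphic Riemannian metric on this product, and $\gamma_0(t)=(v_0, t)$ is a geodesic. We write $\langle\ ,\ \rangle$ for this complex bilinear metric.

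After shrinking $D$, all unit speed holomorphic geodesics $\gamma$ near $\gamma_0$ are defined on $D$. They are parametrized by $\gamma'(t_1)$, and the geodesics of $M$ form a totally real submanifold of maximal dimension among them.
\bigskip

\underline{Step 2}.\ We determine the multiplicity of the conjugate points $\gamma(t_\pm)$. First let $\gamma$ be a geodesic of $M$ near $\gamma_0$. Its tensors $C, S$ continue to $D$ by the Jacobi equation. So does $Z$, since $\det S=\theta\ne0$ on $D$. We have
\[
Z(t_+)-Z(t_-)=2i\im Z(t_+).
\]
Let $\mathcal{K}\subset\R^m$ be the kernel of $\im Z(t_+)$. For $0\ne\xi\in\mathcal{K}$, the harmonic function $\im\xi^TZ\xi$ vanishes at $t_+$, and it is positive for $0<\im t<b/2$ by Proposition \ref{strip}. Hopf's lemma gives $\re\xi^TZ'(t_+)\xi<0$. Thus the bilinear form $Z'(t_+)$ is nondegenerate on $\mathcal{K}\otimes\C$. It follows that $\det(Z(t)-Z(t_-))$ vanishes at $t_+$ exactly to order $\dim\mathcal{K}$. By \eqref{det}, we get $\dim\mathcal{K}=k$.

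By \eqref{two-point}, the normal Jacobi fields vanishing at both $t_\pm$ are
\[
w_\xi(t)=S(t)\bigl(Z(t)-Z(t_-)\bigr)\xi, \quad \xi\in\mathcal{K}\otimes\C,
\]
and by \eqref{Z-prime} they satisfy
\begin{equation}\label{Gram}
\langle w_\xi'(t_+), w_\eta'(t_+)\rangle=\xi^TZ'(t_+)\eta.
\end{equation}

The condition that the multiplicity be at least $k$ is the vanishing of certain minors, which depend holomorphically on $\gamma$. It therefore holds for all complex geodesics near $\gamma_0$. By semicontinuity, their multiplicity is exactly $k$. In the same way, the identity $\det Y(t)=\theta(t-s)$ of \S\ref{jacobi} extends to these geodesics.
\bigskip

\underline{Step 3}.\ We consider the focal manifold of $p=\gamma_0(t_-)$. For a complex unit vector $u$ at $p$ near $\gamma_0'(t_-)$, let $\gamma_u$ be the geodesic with $\gamma_u'(t_-)=u$. By Step 2, the map $u\mapsto\gamma_u(t_+)$ has constant rank $m-k$. Its image is locally a complex submanifold $F$ through $q=\gamma_0(t_+)$.

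The normal space $\mathcal{N}=(T_qF)^\perp$ has dimension $k+1$. It contains $\gamma_0'(t_+)$ by the Gauss lemma. It also contains all $w_\xi'(t_+)$, since the Wronskian of two Jacobi fields vanishing at $t_-$ is zero. By \eqref{Gram}, these vectors span $\mathcal{N}$ and the metric is nondegenerate on $\mathcal{N}$. The map $u\mapsto\gamma_u'(t_+)$ is an immersion into the unit normal bundle of $F$. Both spaces have dimension $m$, so this map is a local biholomorphism.

Let $j$ be the Jacobian of the normal exponential map of $F$, restricted to $\mathcal{N}$. It is holomorphic near $0$, and $j(0)=1$. For a unit vector $\nu\in\mathcal{N}$, the Jacobi tensor of $F$ along $\exp_q(r\nu)$ has determinant $r^kj(r\nu)$. If $\nu$ is near $\gamma_0'(t_+)$, its columns span the normal Jacobi fields which vanish at $p$. Hence
\[
r^kj(r\nu)=c\,\theta(ib+r),
\]
where $c$ is fixed by $j(0)=1$ and so does not depend on $\nu$.

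Thus each homogeneous term of the Taylor series of $j$ is constant on an open subset of the quadric $\{\nu\in\mathcal{N}\ |\ \langle\nu, \nu\rangle=1\}$. This quadric is connected, since $\mathcal{N}$ is nondegenerate of dimension at least two. Therefore each term is constant on the whole quadric. Comparing $\nu$ and $-\nu$, we see that the terms of odd degree vanish. This proves \eqref{reflection}.
\end{proof}

\subsection{A homogeneous limit}
\begin{prop}\label{limit}
There are points $x_l\in M$ such that $(M, x_l)$ converges in the pointed smooth topology to a simply connected homogeneous harmonic manifold $M_\infty$ with density $\theta$.
\end{prop}
\begin{proof}
We first show that $g_t^{-1}\to0$ uniformly on the unit sphere as $t\to\infty$. By \eqref{det} and Proposition \ref{periodic}, the function
\[
d(t):=\det\bigl(Z(v, t)-Z(v, 1)\bigr)=\frac{\theta(t-1)}{\theta(t)\theta(1)}
\]
is independent of $v$ and has a finite positive limit. For $2\le s\le t$, the eigenvalues of $Z(t)-Z(1)$ relative to $Z(s)-Z(1)$ are at least $1$, and their product is $d(t)/d(s)$. Hence
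\[
0\le Z(t)-Z(s)\le\Bigl(\frac{d(t)}{d(s)}-1\Bigr)\bigl(Z(s)-Z(1)\bigr).
\]
Taking $s=2$ shows that $Z$ is uniformly bounded for $t\ge2$. The same inequality then shows that
\[
\int_s^{s+1}g_t^{-1}dt=Z(s+1)-Z(s)\to0
\]
uniformly. Since there are no conjugate points, \eqref{minus-four} and Riccati comparison bound the shape operators of all geodesic spheres of radius at least $1$. Thus the metrics $g_t$, $s\le t\le s+1$, are uniformly comparable, and the claim follows.

Next let $f$ be a scalar curvature invariant. All $\nabla^jR$ are bounded, because $M$ is a complete Einstein manifold with $|R|$ constant. In particular $f$ is bounded. By \eqref{polar}, $f$ is a rational expression over $\calA$ in the entries of $Z$ and their derivatives. By Lemma \ref{family} and Proposition \ref{periodic}, these entries are algebraic over the fraction field of $\calA[e^t]$. This field is closed under differentiation, so their derivatives are algebraic as well. Hence there is a relation
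\[
\sum_{a=0}^{a_0}e^{at}p_a\bigl(v, f(v, t)\bigr)=0, \quad p_a\in\calA[T], \quad p_{a_0}\ne0.
\]
Write $P_f:=p_{a_0}$. Dividing by $e^{a_0t}$, we obtain
\begin{equation}\label{top}
P_f\bigl(v, f(v, t)\bigr)\to0 \quad (t\to\infty),
\end{equation}
locally uniformly in $v$. There are countably many complete contractions $f$. We can therefore choose $v_*\in\mathcal{U}$ such that none of the polynomials $P_f(v_*, \cdot)$ is zero.

Put $x_l=\exp_o(lv_*)$. In normal coordinates at $x_l$, the metric is defined on all of $\R^n$. It has density $\theta$, and its derivatives of all orders are locally bounded uniformly in $l$. A subsequence converges smoothly to a metric on $\R^n$ for which the coordinates are again normal. The limit $M_\infty$ is thus complete, simply connected, and harmonic with density $\theta$.

By the first paragraph, the angular coordinate $v$ tends to $v_*$ uniformly on balls of any fixed radius about $x_l$. By \eqref{top}, the invariant $f$ of $M_\infty$ takes its values among the roots of $P_f(v_*, \cdot)$, and so it is constant. Hence $M_\infty$ is homogeneous by \S\ref{DRspaces} (a).
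\end{proof}

\subsection{Rigidity of the symmetric curvature tensors}
It is convenient to reverse the sign of the curvature here. Let $R^0$ be the curvature tensor of $\C P^N$ $(N\ge2)$, $\mathbb{H}P^N$ $(N\ge2)$ or $\mathbb{O}P^2$, with sectional curvature in $[1, 4]$. For a unit vector $v$, let $V_v$ be the eigenspace of $R^0_v$ with eigenvalue $4$. The only other eigenvalue on $v^\perp$ is $1$.

\begin{prop}\label{rigid}
Let $R$ be an algebraic curvature tensor on $\R^n$ such that
\[
\Ric R=\Ric R^0, \quad |R|=|R^0|, \quad Q(R)=Q(R^0),
\]
and such that $\tr R_v^2=\tr(R^0_v)^2$ and $R_v\le4$ for all unit vectors $v$. If $R$ is sufficiently close to the $O(n)$-orbit of $R^0$, then it lies in this orbit.
\end{prop}
\begin{proof}
Suppose not. After rotating, we obtain solutions $R^0+\varepsilon_l\rho_l$ with $\varepsilon_l\downarrow0$ and $|\rho_l|=1$, whose nearest point in the orbit is $R^0$. We may assume that $\rho_l\to\rho$. Then
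\begin{equation}\label{rho-1}
|\rho|=1, \quad \Ric\rho=0, \quad \rho\perp\mathfrak{so}(n)\cdot R^0.
\end{equation}
We also have $\tr(R^0_v\rho_v)=0$, so the quadratic form $\rho_v$ has trace zero on $V_v$. The inequality $R_v\le4$ shows that it is nonpositive on $V_v$. Therefore
\begin{equation}\label{rho-2}
\rho(v, w, v, w)=0 \quad\text{for all }w\in V_v.
\end{equation}
We derive a contradiction in each of the three cases. The first two share the following computations.
\bigskip

\underline{The second variation of $Q$}.\ For $\C P^N$ and $\mathbb{H}P^N$ we have
\[
R^0=g\wedge g+\sum_{\alpha=1}^kK_{J_\alpha}, \quad (K_J)_{ijkl}:=J_{ik}J_{jl}-J_{il}J_{jk}+2J_{ij}J_{kl},
\]
where the $J_\alpha$ are the standard anticommuting complex structures, and their number is $1$ or $3$. Let $c$ be the Einstein constant of $R^0$, and let $W=R^0-\frac{c}{n-1}g\wedge g$ be its Weyl part.

The curvature tensors invariant under $U(N)$, or under $Sp(N)Sp(1)$, are spanned by $R^0$ and $g\wedge g$. Hence $Q(R^0, R^0, \cdot)=2\mu\langle R^0, \cdot\rangle$ on Ricci flat tensors, for some constant $\mu$. The condition on $|R|$ gives $\langle R^0, \rho_l\rangle=-\varepsilon_l/2$. Expanding the condition on $Q$ to second order, we then obtain
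\begin{equation}\label{second}
Q(R^0, \rho, \rho)=\mu.
\end{equation}

To compute $\mu$, we note that every curvature tensor $R$ satisfies
\begin{equation}\label{unit}
A(R, R, g\wedge g)=2|R|^2, \quad B(R, R, g\wedge g)=|\Ric R|^2-\frac12|R|^2.
\end{equation}
Together with \eqref{Lich} for $R^0$, this gives $(A+4B)(R^0, R^0, W)=2c|W|^2$. Since $Q=24A-7(A+4B)$, we get
\[
\mu=24a-7c, \quad a:=\frac{A(R^0, R^0, W)}{2|W|^2}
=\frac{(n-1)A(R^0)-2c|R^0|^2}{2\bigl((n-1)|R^0|^2-2nc^2\bigr)}.
\]
Here $|R^0|^2$ and $A(R^0)$ are the sums of the squares and of the cubes of the eigenvalues of $\omega_{ij}\mapsto R^0_{ijkl}\omega_{kl}$. The values are as follows:
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c}
 & c & \text{nonzero eigenvalues (multiplicities)} & a & \mu \\ \hline
\C P^N & 2N+2 & 4N+4\ (1), \quad 4\ (N^2-1) & \frac{4N+10}{3} & 18N+66 \\
\mathbb{H}P^N & 4N+8 & 8N\ (3), \quad 8\ (2N^2+N) & \frac{8N+4}{3} & 36N-24
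\end{array}
\]

We now compute the left-hand side of \eqref{second}. Let $J=\sum x_\alpha J_\alpha$ with $|x|=1$. Decompose $\rho=\rho^0_J+\rho^2_J+\rho^4_J$ according to the weights $0, \pm2, \pm4$ of the circle $e^{sJ}$. By \eqref{rho-2}, the holomorphic sectional curvature of $\rho$ with respect to $J$ vanishes. In a unitary frame, this and the Bianchi identity give
\begin{equation}\label{skew}
\rho_{a\ol bc\ol d}=-\rho_{c\ol ba\ol d}, \quad \rho_{ac\ol b\,\ol d}=2\rho_{a\ol bc\ol d}.
\end{equation}

We claim that $\rho(J)_{pq}:=J_{kl}\rho_{klpq}$ vanishes. By \eqref{skew} we have $0=(\Ric\rho)_{c\ol d}=3\rho_{a\ol ac\ol d}$, so the skew matrix $\rho(J)$ anticommutes with $J$. As this holds for every $x$, the matrices $\rho(J_\alpha)$ satisfy the linearized Clifford relations at $(J_\alpha)$. Orthogonal representations of a finite group are infinitesimally rigid, so $\rho(J_\alpha)=[X, J_\alpha]$ for some $X\in\mathfrak{so}(n)$. The Bianchi identity gives $\langle K_J, \rho\rangle=3\langle\rho(J), J\rangle$ for every skew matrix $J$. Thus the last condition in \eqref{rho-1} yields
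\[
0=\sum_\alpha\langle\rho(J_\alpha), [X, J_\alpha]\rangle=\sum_\alpha|\rho(J_\alpha)|^2,
\]
which proves the claim.

We set
\[
\tau_J:=\langle\rho(J\cdot, J\cdot, \cdot, \cdot), \rho\rangle, \quad
\sigma_J:=\langle\rho(J\cdot, \cdot, J\cdot, \cdot), \rho\rangle.
\]
Since $\rho(J)=0$, we have $A(K_J, \rho, \rho)=2\tau_J$. By the identity $\rho_{ipkq}-\rho_{kpiq}=\rho_{ikpq}$, the three terms of $K_J$ contribute $0$, $\sigma_J-\tau_J/2$ and $2\sigma_J$ to $B(K_J, \rho, \rho)$. Hence $Q(K_J, \rho, \rho)=48\tau_J-84\sigma_J$.

By \eqref{skew}, the two components of $\rho^0_J$ whose first two indices have the same type each carry $1/3$ of $|\rho^0_J|^2$, and the other four each carry $1/12$. The contributions of $\rho^2_J$ to $\tau_J$ and $\sigma_J$ cancel by the curvature symmetries. It follows that
\begin{equation}\label{tau}
\tau_J=-|\rho^4_J|^2-\frac13|\rho^0_J|^2, \quad \sigma_J=-|\rho^4_J|^2+\frac23|\rho^0_J|^2.
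\end{equation}
Finally, $Q(g\wedge g, \rho, \rho)=48$ by \eqref{unit}. Thus \eqref{second} becomes
\begin{equation}\label{key}
\mu=48+\sum_\alpha Q(K_{J_\alpha}, \rho, \rho), \quad\text{where}\quad Q(K_J, \rho, \rho)=36|\rho^4_J|^2-72|\rho^0_J|^2.
\end{equation}
\medskip

\underline{Case 1: $\C P^N$}.\ Equation \eqref{key} gives $18N+66\le84$, which is false for $N\ge2$.
\bigskip

\underline{Case 2: $\mathbb{H}P^N$}.\ Write $\rho=\rho_{(1)}+\rho_{(3)}+\rho_{(5)}$, where $\rho_{(d)}$ is the $Sp(1)$-isotypic component for the irreducible representation of dimension $d$. By Schur's lemma, the average over $x\in S^2$ of the projection onto one weight space of $J$ in that representation is $1/d$. Hence the averages of $|\rho^4_J|^2$ and $|\rho^0_J|^2$ are, respectively,
\[
\frac25|\rho_{(5)}|^2 \quad\text{and}\quad |\rho_{(1)}|^2+\frac13|\rho_{(3)}|^2+\frac15|\rho_{(5)}|^2.
\]
Since $K_J$ and $\tau_J$ are quadratic in $x$, their sums over $\alpha$ are three times their averages. Equation \eqref{key} therefore reads
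\[
36N-24=48-216|\rho_{(1)}|^2-72|\rho_{(3)}|^2.
\]
This forces $N=2$ and $\rho=\rho_{(5)}$. In that case \eqref{tau} gives $\sum\tau_{J_\alpha}=-7/5$. However, the operator $\sum J_\alpha\otimes J_\alpha$ has only the eigenvalues $3$ and $-1$, so $\sum\tau_{J_\alpha}\ge-1$. This is a contradiction.
\bigskip

\underline{Case 3: $\mathbb{O}P^2$}.\ Let $I_0, \dots, I_8$ be the anticommuting symmetric involutions of $\R^{16}$ which define the $Spin(9)$-structure. Then
\[
R^0=4\,g\wedge g+K, \quad K:=\sum_{\alpha=0}^8I_\alpha\wedge I_\alpha-g\wedge g.
\]
The {\it octonionic lines} are the kernels of the forms $g-\sum x_\alpha I_\alpha$ with $|x|=1$, and $\R v\oplus V_v$ is the line containing $v$. By \eqref{rho-2}, $\rho$ belongs to the space $\mathcal{V}$ of curvature tensors whose restriction to every line is zero.

We first show that
\begin{equation}\label{V}
\mathcal{V}=\mathfrak{gl}(16, \R)\cdot K,
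\end{equation}
where $X\cdot K$ is the sum of the four tensors obtained by inserting $X$ into one argument of $K$. The matrices $I_\alpha$ generate a Lie algebra $\mathfrak{so}(9, 1)$. It acts on ${\rm span}(g, I_0, \dots, I_8)$ by the vector representation. Hence $Spin(9, 1)$ fixes $K$ and permutes the lines, and $\mathcal{V}$ is a submodule of
\[
S^2(\Lambda^2\R^{16})=\mathbf{1}+\mathbf{54}+\mathbf{210}+\mathbf{770}+\mathbf{1050}+\mathbf{1050}'+\mathbf{4125};
\]
see the $SO(10)$ tables in \cite{Sl}. The highest weights of the nontrivial summands are, in order,
\[
(2), \quad (1, 1, 1, 1), \quad (2, 2), \quad (2, 1, 1, 1, \pm1), \quad (2, 2, 2).
\]
The matrix $I_0$ acts on the vector representation with eigenvalues $0, \pm2$. So it has the eigenvalue $4$ on every summand other than $\mathbf{1}$ and $\mathbf{210}$. On the other hand, the components of a tensor with eigenvalues $\pm4$ are its restrictions to the two eigenspaces of $I_0$, which are lines. Thus $\mathcal{V}\subset\mathbf{1}+\mathbf{210}$.

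The tensor $K$ vanishes whenever three of its arguments lie in one line, so $\mathfrak{gl}(16, \R)\cdot K\subset\mathcal{V}$. We have $\mathfrak{gl}(16, \R)=\mathbf{1}+\mathfrak{so}(9, 1)+\mathbf{210}$, and neither the first nor the last summand annihilates $K$, since $K$ is not $SO(16)$-invariant. This proves \eqref{V}.

The symmetric matrices are spanned by the identity, the $I_\alpha$, and the products of four distinct $I_\alpha$. By \eqref{V} we can therefore write
\[
\rho=X_0\cdot K+sK+X_4\cdot K,
\]
where $X_0$ is skew, $s\in\R$, and $X_4$ is a combination of such products. We have $\Ric K=-24g$. Since $X_4$ is orthogonal to the identity and to the $I_\alpha$, and $\sum I_\alpha X_4I_\alpha=X_4$, we also have $K_{ipkq}(X_4)_{ik}=0$. Hence
\[
0=\Ric\rho=-24sg-48X_4.
\]
It follows that $\rho=X_0\cdot K=X_0\cdot R^0$, which contradicts \eqref{rho-1}.
\end{proof}

\subsection{Identification of the limit}
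Let $M_\infty$ be the limit in Proposition \ref{limit}. It is noncompact, and it is nonflat because $|R|$ is determined by $\theta$. By \S\ref{DRspaces} (b), it is either a noncompact symmetric space of rank one or a nonsymmetric Damek--Ricci space. We check that each of the conditions (i)--(iv) excludes the second possibility.

Condition (i) passes to $M_\infty$, so \S\ref{DRspaces} (c) applies. Under (ii), the density of a Damek--Ricci space determines $(m, k)$, and no nonsymmetric one has any of the listed densities; see \S\ref{DRspaces}. Under (iv) there is nothing to check.

Under (iii), after passing to a subsequence, $M_\infty$ carries a parallel orthogonal complex structure $J$. Suppose that it is a Damek--Ricci space with $k\ge2$. Its Ricci tensor is negative definite, so it has only finitely many such structures, and $J$ is left invariant. Write the unit vector $Je_0$ as $U+Y_0$ with $U\in\mathfrak{v}$ and $Y_0\in\mathfrak{z}$. Take a unit vector $Y\in\mathfrak{z}$ orthogonal to $Y_0$. By \eqref{DR-conn},
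\[
2JY=\nabla_Y(Je_0)=-J_YU.
\]
This is impossible since $|U|\le1$.

Thus $M_\infty$ is symmetric in all cases. If it is a real hyperbolic space, the normalization $b=\pi/2$ makes its curvature $-4$. Then $\tr R_v=-4m$ on $M$, and \eqref{minus-four} shows that $M$ has constant curvature.

Otherwise, the normalization makes the curvature tensor of $M_\infty$ equal to $-R^0$, with $R^0$ as in Proposition \ref{rigid}. The manifolds $M$ and $M_\infty$ have the same density. By \S\ref{identities} and \eqref{minus-four}, the negative of the curvature tensor of $M$ satisfies the equations and the inequality of Proposition \ref{rigid} at every point. On the unit ball about $x_l$, for large $l$, it is uniformly close to the orbit of $R^0$. It therefore lies in this orbit.

The right-hand side of \eqref{Lich} then has the same value on this ball as on $M_\infty$, so $\nabla R=0$ on the ball. By analyticity, $\nabla R=0$ on $M$. Hence $M$ is a simply connected symmetric space with the same curvature tensor as $M_\infty$, and so it is isometric to $M_\infty$. This proves Theorem \ref{main-thm}.

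\begin{thebibliography}{BCG}
\bibitem[AS]{AS} T. Arias-Marco and D. Schueth, {\it Local symmetry of harmonic spaces as determined by the spectra of small geodesic spheres}, Geom. Funct. Anal. {\bf 22} (2012), 1--21; arXiv:1001.1611.
\bibitem[BFL]{BFL} Y. Benoist, P. Foulon and F. Labourie, {\it Flots d'Anosov \`a distributions stable et instable diff\'erentiables}, J. Amer. Math. Soc. {\bf 5} (1992), 33--74.
\bibitem[BTV]{BTV} J. Berndt, F. Tricerri and L. Vanhecke, {\it Generalized Heisenberg groups and Damek--Ricci harmonic spaces}, Lecture Notes in Math. {\bf 1598}, Springer, 1995.
\bibitem[Be]{Be} A. L. Besse, {\it Manifolds all of whose geodesics are closed}, Springer, 1978.
\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, {\it Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. {\bf 5} (1995), 731--799.
\bibitem[Ca]{Ca} E. Calabi, {\it Isometric imbedding of complex manifolds}, Ann. of Math. {\bf 58} (1953), 1--23.
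\bibitem[DR]{DR} E. Damek and F. Ricci, {\it A class of nonsymmetric harmonic Riemannian spaces}, Bull. Amer. Math. Soc. {\bf 27} (1992), 139--142.
\bibitem[Do]{Do} I. Dotti, {\it On the curvature of certain extensions of $H$-type groups}, Proc. Amer. Math. Soc. {\bf 125} (1997), 573--578.
\bibitem[FL]{FL} P. Foulon and F. Labourie, {\it Sur les vari\'et\'es compactes asymptotiquement harmoniques}, Invent. Math. {\bf 109} (1992), 97--111.
\bibitem[He]{He} J. Heber, {\it On harmonic and asymptotically harmonic homogeneous spaces}, Geom. Funct. Anal. {\bf 16} (2006), 869--890.
\bibitem[Kn]{Kn} G. Knieper, {\it New results on noncompact harmonic manifolds}, Comment. Math. Helv. {\bf 87} (2012), 669--703.
\bibitem[LS]{LS} L. Lempert and R. Sz\H{o}ke, {\it Global solutions of the homogeneous complex Monge--Amp\`ere equation and complex structures on the tangent bundle of Riemannian manifolds}, Math. Ann. {\bf 290} (1991), 689--712.
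\bibitem[Mo]{Mo} N. Mok, {\it Extension of germs of holomorphic isometries up to normalizing constants with respect to the Bergman metric}, J. Eur. Math. Soc. {\bf 14} (2012), 1617--1656.
\bibitem[Ni]{Ni} Y. Nikolayevsky, {\it Two theorems on harmonic manifolds}, Comment. Math. Helv. {\bf 80} (2005), 29--50.
\bibitem[PTV]{PTV} F. Pr\"ufer, F. Tricerri and L. Vanhecke, {\it Curvature invariants, differential operators and local homogeneity}, Trans. Amer. Math. Soc. {\bf 348} (1996), 4643--4652.
\bibitem[RR]{RR} K. Ramachandran and A. Ranjan, {\it Harmonic manifolds with some specific volume densities}, arXiv:dg-ga/9603013.
\bibitem[Si]{Si} I. M. Singer, {\it Infinitesimally homogeneous spaces}, Comm. Pure Appl. Math. {\bf 13} (1960), 685--697.
\bibitem[Sl]{Sl} R. Slansky, {\it Group theory for unified model building}, Phys. Rep. {\bf 79} (1981), 1--128.
\bibitem[Sz]{Sz} Z. I. Szab\'o, {\it The Lichnerowicz conjecture on harmonic manifolds}, J. Differential Geom. {\bf 31} (1990), 1--28.
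\bibitem[P1]{Le} {\it Ledger defects, harmonic obstructions for 2-Stein models, and horospherical rigidity}, preprint (2026), arXiv:2612.17994.
\bibitem[P2]{Cl} {\it The Lichnerowicz conjecture for closed harmonic manifolds}, preprint (2026), arXiv:2612.21480.
\end{thebibliography}

\end{document}
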